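\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}

\title{Holomorphic Anosov diffeomorphisms of infra-nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ghys conjectured that every holomorphic Anosov diffeomorphism is biholomorphically conjugate to an affine automorphism of a complex infra-nilmanifold. We prove this for all compact complex manifolds homeomorphic to an infra-nilmanifold, which covers every topological type known to carry an Anosov diffeomorphism. There is no assumption on the dimension, the nilpotency class or the invariant distributions. Thus Ghys's conjecture is a consequence of the Anosov--Smale conjecture.
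\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold. An automorphism $f$ of $X$ is called \emph{Anosov} if $TX=E^u\oplus E^s$ for two continuous invariant subbundles that are uniformly contracted by the iterates of $f^{-1}$ and of $f$, respectively. The standard examples come from a simply connected nilpotent real Lie group $N$ with a left-invariant complex structure. A \emph{complex infra-nilmanifold} is the quotient of $N$ by a freely acting group of holomorphic affine maps that contains a lattice of $N$ with finite index.

\begin{conjecture}[Ghys \cite{Ghy95}]\label{conj:ghys}
Every holomorphic Anosov diffeomorphism is biholomorphically conjugate to an affine automorphism of a complex infra-nilmanifold.
\end{conjecture}

\begin{conjecture}[Anosov--Smale, cf.~\cite{Sma67}]\label{conj:smale}
A closed manifold with an Anosov diffeomorphism is homeomorphic to an infra-nilmanifold.
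\end{conjecture}

Ghys proved Conjecture~\ref{conj:ghys} for surfaces. Cantat \cite{Can04} treated projective manifolds when $E^u$ and $E^s$ are holomorphic or one of them has rank one. Zhang proved the conjecture when $f$ is bi-Lipschitz conjugate to an affine map \cite{Zha26a}. He also proved it when one distribution has rank one, and when $X$ is homeomorphic to a torus and both distributions are holomorphic \cite{Zha26b}. In \cite{Zha26b} he asked whether a nonstandard complex structure on a real torus can carry a holomorphic Anosov diffeomorphism, and whether the last result extends to infra-nilmanifolds.

We show that a topological conjugacy to an affine map is enough.

\begin{theorem}\label{thm:main}
Let $f$ be a holomorphic Anosov diffeomorphism of $X$. Let $h\colon X\to X_0$ be a homeomorphism onto an infra-nilmanifold that conjugates $f$ to a hyperbolic affine automorphism. Then $h$ is biholomorphic for a structure of complex infra-nilmanifold on $X_0$.
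\end{theorem}

By the Franks--Manning theorem \cite{Fra70,Man74}, such an $h$ exists whenever $X$ is homeomorphic to an infra-nilmanifold. This gives the following corollary, which answers both of Zhang's questions.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item Conjecture~\ref{conj:ghys} holds whenever $X$ is homeomorphic to an infra-nilmanifold. In particular, Conjecture~\ref{conj:smale} implies Conjecture~\ref{conj:ghys}.
\item A complex manifold that is homeomorphic to a real torus and has a holomorphic Anosov diffeomorphism is a complex torus.
\end{enumerate}
\end{corollary}

What remains of Conjecture~\ref{conj:ghys} is therefore the topological statement of Conjecture~\ref{conj:smale} for holomorphic maps. We do not address it here.

\medskip\noindent\textbf{Difficulty in higher codimension.}
We must show that the left translations of $N$ are holomorphic, although $h$ is a priori only H\"older. In \cite{Zha26b} the translations of a torus are obtained from holomorphic holonomies. In general the holonomies are not holomorphic, even for affine examples \cite[Section~5]{Zha26b}. Moreover, in the smooth category, constant periodic data do not force $h$ to be smooth \cite{dlL92}.

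We climb the upper central series of $N$, with three steps at each level. First, iterated differences of holomorphic functions along pseudo-orbits decay faster than any exponential: a div--curl argument (cf.~\cite{Mur78}) improves every finite rate. Second, the ellipticity of $\bar\partial$ turns this decay into a bound on Fourier spectra. A holomorphic function of polynomial growth on an unstable leaf has its spectrum in a fixed set of dimension zero. Third, these functions form an algebra, and an uncertainty principle forces them to be polynomials.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} sets up the induction and gives three auxiliary lemmas. Section~\ref{sec:volume} constructs invariant volume forms. The first step occupies Sections~\ref{sec:diff} and~\ref{sec:decay}, and the second Section~\ref{sec:spec}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

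\section{Preliminaries}\label{sec:prelim}

For the basic theory of Anosov diffeomorphisms, see \cite{Bow75,KH95}.

\subsection{The setting}
Lift $h$ to the universal covers. The lifted affine map has a fixed point, which we move to the identity $e$ by a right translation. After passing to a finite cover, we have a simply connected nilpotent Lie group $N$, a lattice $\Gamma$, and a hyperbolic automorphism $A$ with $A\Gamma=\Gamma$. The \emph{topological} manifold $N$ has a complex structure for which $A$ and the left translations by $\Gamma$ are holomorphic, and $A$ is Anosov on $X=\Gamma\backslash N$. The word \emph{smooth} refers to this complex atlas, and \emph{Lie-smooth} to the Lie structure. We write $|x|$ for the norm of $\log x$, and $\|\cdot\|_2$ for the $L^2$-norm of Haar measure on $X$.

Let $U,S\subset N$ be the unstable and stable subgroups, of real dimensions $2k$ and $2l$. Put $D=|\det A|_{\fu}|$, and let $B\subset U$ be a ball about $e$. We use the following standard facts.
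\begin{itemize}
\item We have $N=US=SU$, and the factorisations are polynomial. The right action of $U$ on $X$ is uniquely ergodic. Hence the leaves are dense, and the $A^n$-images of a piece of unstable leaf equidistribute.
\item The leaves $xU$ and $xS$ are complex submanifolds. Locally they are holomorphic graphs of uniform size, H\"older continuous in $x$. The Lie and Hermitian distances are locally bi-H\"older equivalent.
\item A continuous function that is holomorphic along both foliations is smooth by Journ\'e's lemma \cite{Jou88}, and hence holomorphic.
\end{itemize}
The letter $\theta$ denotes a small positive constant that depends only on these data.

Let $1=Z_0\subset Z_1\subset\cdots$ be the upper central series of $N$. Fix $P=Z_i\ne N$ and $Q=Z_{i+1}$, and write $P^u=P\cap U$, and so on. \emph{From now on we assume that $P$ acts holomorphically by left translations.} Our aim is to prove the same for $Q$. Put
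\[
G=\Gamma P,\qquad \Lambda=(\Gamma\cap Q)P .
\]
Since $Q$ is central modulo $P$, the group $\Lambda$ is normal in $N$. The group $G$ acts properly and cocompactly. It acts smoothly by \cite{BM46}, so we may fix a $G$-invariant Hermitian metric.

\subsection{Leafwise forms}
A form along the leaves $xU$ is written in the left-invariant coframe, as a function with values in $\bigwedge\fu_\CC^*$. Forms of top degree are identified with functions. Put $|\alpha|_n=D^{n/2}|(A^{-n})^*\alpha|$. If $\alpha,\beta$ have complementary degrees, $\vartheta$ has degree one and $n\ge0$, then
\begin{equation}\label{eq:wedge}
|\alpha\wedge\beta|\lesssim|\alpha|_n|\beta|_n,\qquad
|\vartheta\wedge\alpha|_n\lesssim e^{-\theta n}|\vartheta|\,|\alpha|_n .
\end{equation}
An element $Y\in\fu$ acts on the coefficients by differentiation. Cartan's formula reads $di_Y+i_Yd=Y+\nu_Y$, where $\nu_Y$ is the coadjoint action. Fix $M\ge2$ with $\nu_Y^M=0$ for all $Y$. Then
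\begin{equation}\label{eq:cartan}
Y^M=(di_Y+i_Yd)R_Y,\qquad R_Y=\sum_{j<M}Y^{M-1-j}(-\nu_Y)^j .
\end{equation}

\subsection{Auxiliary results}

\begin{lemma}[cf.~\cite{Bla79}]\label{lem:reduced}
Let $\tau$ be a closed form whose coefficients are smooth vectors in a unitary representation of $U$. Let $\tau^{\mathrm{inv}}$ be its projection to the invariant vectors. Then $\tau-\tau^{\mathrm{inv}}$ is a limit of exact forms.
\end{lemma}

\begin{proof}
Decompose the representation along the upper central series of $U$. We may assume that one term acts trivially and that the next term has no invariant vector. Any $Y$ in the Lie algebra of the latter commutes with $d$. By \eqref{eq:cartan}, the form $(1-T^{-1}\int_0^Te^{tY}dt)^M\tau$ is exact. As $T\to\infty$ it tends to $\tau$ minus the projection of $\tau$ to $\ker Y$. This projection is again closed, and we repeat the argument for a basis of such $Y$.
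\end{proof}

Let $I$ be an interval of length $n$ with integer endpoints. A set of integers $J\subset I$ is \emph{$\eps$-dense} if it meets every subinterval of length $\eps n$. It is \emph{$\delta$-separated} if the points of $J$ and the two endpoints are at mutual distance at least $\delta n$.

\begin{lemma}\label{lem:cover}
Given $p,\eps',\eta>0$, there is $\eps>0$ with the following property for each $\delta$ and all large $n$. Let $J$ be $\eps$-dense and $\delta$-separated in $I$. Let $I'\subset I$ be an interval such that $J\cap I'$ is covered by subsets $J_1,\dots,J_p$ of $J$. Then $I'$ contains disjoint intervals of total length at least $|I'|-\eta n$, in each of which some $J_i$ is $\eps'$-dense. Each has length at least $\eps n$, and its endpoints are at distance at least $\delta n/3$ from $J$.
\end{lemma}

\begin{proof}
Let $L\subset I'$ be an interval with $(\eps'/3)^p|L|\ge10\eps n$. If $J_1$ is not $\eps'/3$-dense in $L$, pass to a subinterval of relative length $\eps'/3$ that misses $J_1$, and continue with $J_2$. Since $J$ is $\eps$-dense, this process stops at an interval in which some $J_i$ is $\eps'/3$-dense. Remove that interval and repeat in the remaining pieces.

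After a number of rounds depending only on $p,\eps',\eta$, the pieces still being processed have total length at most $\eta n/2$. The pieces too short to be processed are bounded in number, so their total length is $O(\eps n)$. Finally, move each endpoint inwards by at most $\delta n$.
\end{proof}

Let $V$ be a finite-dimensional real vector space. The \emph{spectrum} of a function of polynomial growth on $V$ is the support of its Fourier transform. We call a closed set $\Sigma\subset V^*$ \emph{thin} if its unit neighbourhood meets the ball of radius $r$ in a set of measure $r^{o(1)}$ as $r\to\infty$.

\begin{lemma}\label{lem:thin}
Let $F\colon V\to\mathbb R$ be locally H\"older, with H\"older norm $O((1+|y|)^d)$ on the unit ball about $y$. Suppose that for each finite set of translates of $F$, all polynomials in these translates have their spectra in one thin set. Then $F$ is a polynomial.
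\end{lemma}

\begin{proof}
Otherwise the spectrum contains some $\xi\ne0$. Choose $y_0$ with $e^{i\xi(y_0)}\ne1$. The $m$-th difference $F_m$ of $F$ with step $y_0$ is then nonzero for every $m$. We may take $d$ to be a positive integer. For large $R$ put $s_m=\sup|F_m(y)|(1+|y|/R)^{-d}$, so that $1\lesssim s_m\lesssim R^d$. Hence $s_{m+1}\ge R^{-1/10}s_m$ for some $m\le20d$. Choose $y_1$ at which $s_{m+1}$ is attained up to a factor $2$, and put
\[
w(y)=F_m(y_1+y)\big/\bigl(s_m(1+|y_1|/R)^d\bigr).
\]
Then $|w(y)|\le(1+|y|/R)^d$ and $|w(y_0)-w(0)|\ge R^{-1/10}/2$. The local H\"older norm of $w$ is $O(R^d(1+|y|/R)^d)$.

Fix a function $\kappa$ with spectrum in the unit ball such that $|\kappa|+|\nabla\kappa|\lesssim e^{-|y|^{3/4}}$ and $|\kappa|\ge1$ on the segment $[0,y_0]$. The Fourier transform of a narrow Gevrey bump function will do. For $c$ between $w(0)$ and $w(y_0)$, put
\[
W_c=\kappa\cdot\bigl(1-4^{-d-1}(w-c)^2\bigr)^{\lfloor\sqrt R\rfloor}.
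\]
By the intermediate value theorem, $\sup|W_c|\ge1$. For $|y|\ge R$ we have $|W_c(y)|\lesssim e^{-|y|^{3/4}/2}$. Integrating first in $c$ gives $\iint|W_c|^2\lesssim R^{-1/4}$, so $\int|W_c|^2\lesssim R^{-3/20}$ for some $c$.

The H\"older norm of $W_c$ is $R^{O(1)}$. A smooth truncation to frequencies at most $R^{O(1)}$ therefore changes $W_c$ by less than $1/2$. The truncated function has a spectrum of measure $R^{o(1)}$. Fourier inversion and the Cauchy--Schwarz inequality give $1/2\lesssim R^{o(1)-3/40}$, a contradiction.
\end{proof}

\section{Invariant volume forms}\label{sec:volume}

We first transport holomorphic forms on the leaves to the Lie structure. Fix a Lie-smooth probability density $\rho$ on $U$, supported very near $e$. For $t\in[0,1]$, let $\pi_t(x)$ be the point of the local leaf through $x$ that minimises the strictly convex function
\[
z\longmapsto(1-t)\int\rho(v)\dist(z,xv)^2dv+t\int\rho(v)\dist(Az,A(x)v)^2dv .
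\]
Replacing $x$ by $xu$ only translates $\rho$. So $(t,u)\mapsto\pi_t(xu)$ is smooth from the Lie group $U$ to the leaf, with derivatives continuous in $x$. The maps $\pi_t$ are $G$-equivariant, and $\pi_1=A^{-1}\pi_0A$.

Let $\sigma$ be a holomorphic $k$-form on a piece of unstable leaf, and put $\mu_\sigma=|\sigma\wedge\bar\sigma|$. Pull $\sigma$ back by $(t,x)\mapsto A^{-n}\pi_t(A^nx)$. Restriction to $t=0$ and integration in $t$ give Lie-smooth forms $\tau_n^\sigma$ and $H_n^\sigma$. By the homotopy formula and the mean value inequality,
\begin{equation}\label{eq:tau}
d\tau^\sigma_n=0,\qquad\tau^\sigma_{n+1}-\tau^\sigma_n=dH^\sigma_n,\qquad
|\tau_n^\sigma(x)|_n^2+|H_n^\sigma(x)|_n^2\lesssim\varrho_n(x):=D^n\mu_\sigma(xA^{-n}B).
\end{equation}

\begin{proposition}\label{prop:volume}
There is a nowhere vanishing, H\"older, $G$-invariant section $\Omega^u$ of $\det(E^u)^*$ that is holomorphic on unstable leaves. It satisfies $A^*\Omega^u=c_u\Omega^u$ for a constant $c_u$ with $|c_u|^2=D$. There is an analogous section $\Omega^s$. The form $\Omega=\Omega^u\wedge\Omega^s$ is holomorphic, and $|\Omega\wedge\bar\Omega|$ is a Haar measure.
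\end{proposition}

\begin{proof}
Take a nowhere vanishing $\sigma$ near $x_0$ and a Lie-smooth cut-off $\chi\ge0$ on $U$. For small $y\in U$, put
\[
I_n(y)=\int_U\chi(u)\,\tau_n^\sigma(x_0yu)\wedge\overline{\tau_n^\sigma(x_0u)}.
\]
The $\varrho_n$ are bounded in $L^1$. Stokes' formula, \eqref{eq:wedge} and \eqref{eq:tau} therefore give $|I_{n+1}-I_n|\lesssim e^{-\theta n}$, uniformly in $y$. The maps $A^{-n}\pi_0A^n$ tend uniformly to the identity, so the degree formula gives $|I_n(e)|\to\int\chi\,d\mu_\sigma>0$. Thus $\lim I_n$ is continuous and nonzero near $e$.

On the other hand, $\int|I_n(y)|\,dy\lesssim(\int\varrho_n^{1/2})^2$. If $\mu_\sigma$ were singular with respect to Haar measure on the leaf, then $\varrho_n$ would tend to zero in measure, and this bound would tend to zero. So $\mu_\sigma$ is not singular.

On the leaf, $\mu_\sigma$-almost every point is generic for the SRB measure, and Haar-almost every point is generic for Haar measure. These two invariant measures therefore coincide. Haar measure has maximal entropy $\log D$. Hence the unstable Jacobian is H\"older cohomologous to $D$ \cite{Bow75}. In other words, $\det(E^u)^*$ has a H\"older norm that $A^*$ multiplies by $D^{1/2}$.

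Push a local holomorphic volume form on the leaf of $A^{-n}x$ forward by $A^n$, normalise it at $x$, and take a limit. This gives a holomorphic form of norm one on $xU$, which is unique up to a constant. These forms lift the action of $U$ to the unit circle bundle $\widehat X$ of $\det(E^u)^*$. Their transforms $\tau_0^\sigma$ define a closed form $\tau$ with coefficients in $C(\widehat X)$, homogeneous of degree one on the circles. By equidistribution and $\lim I_n(e)\ne0$, the mean of $\tau\wedge\bar\tau$ is nonzero. By Lemma~\ref{lem:reduced}, it equals the mean of $\tau^{\mathrm{inv}}\wedge\overline{\tau^{\mathrm{inv}}}$.

A nonzero coefficient of $\tau^{\mathrm{inv}}$ yields a measurable $U$-invariant section $\Omega^u$ of $\widehat X$. By ergodicity it is unique up to a constant, so $A^*\Omega^u=c_u\Omega^u$. A measurable solution of a H\"older circle-valued cohomological equation agrees almost everywhere with a H\"older one \cite{PP97}; the proof is local and applies to circle bundles. So $\Omega^u$ is H\"older, and it is holomorphic on every leaf by continuity.

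For $z\in P$, the ratio $z^*\Omega^u/\Omega^u$ at $x$ is a continuous $A$-invariant function of $(x,x^{-1}zx)\in X\times P$. By contraction it equals $1$ on $X\times P^u$ and on $X\times P^s$. Since it is a cocycle, it equals $1$ everywhere.

Finally, $\Omega$ is an eigenform of $A^*$. On a local stable leaf it is the uniform limit of the normalised pull-backs of holomorphic volume forms defined near $A^nx$. So it is holomorphic along stable leaves, likewise along unstable leaves, and hence holomorphic. Its volume is invariant, so it is a multiple of the SRB measure.
\end{proof}

We write $\tau_n^\varphi$ and $H_n^\varphi$ for the forms attached to $\sigma=\varphi\Omega^u$.

\begin{lemma}\label{lem:divcurl}
There is a constant $\kappa_0\ne0$ such that, for all $y,y'\in Q^u$, the uniformly bounded functions $\tau_n^1(xy)\wedge\overline{\tau_n^1(xy')}$ converge weakly to $\kappa_0$ on every unstable leaf.
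\end{lemma}

\begin{proof}
By $P$-invariance, $\tau^1_n(x_0uy)=\tau^1_n(x_0yu)$, so both factors are closed. By Lemma~\ref{lem:reduced} and mollification, $\tau_0^1=\tau^{\mathrm{inv}}+d\eta+r$. Here $\tau^{\mathrm{inv}}$ is constant, $\eta$ and $r$ are continuous on $X$, and $\|r\|_2$ is as small as we wish. Insert this in the first factor, using $\tau^1_n=c_u^{-n}A^{n*}\tau_0^1$, and integrate against a cut-off. The exact term contributes $O(e^{-\theta n})$ by Stokes' formula. By equidistribution, $r$ contributes $O(\|r\|_2)$ in the limit, and the constant term gives $\kappa_0=\tau^{\mathrm{inv}}\wedge\overline{\tau^{\mathrm{inv}}}$. We saw above that this is nonzero.
\end{proof}

\section{Iterated differences along pseudo-orbits}\label{sec:diff}

\subsection{The maximal functions}
Let $J\subset I=[a,b]$ be $\delta$-separated, with $n=b-a$ large. Let $x\in N$, and let $g_j\in\Lambda$ for $j\in J$. We call $\gamma_j=A^j(x^{-1}g_jx)\in\Lambda$ the \emph{jumps at $x$}, and assume that they are bounded. For $\omega\subset J$, let $g_\omega$ be the product of the $g_j$ with $j\in\omega$, in increasing order. Define $u_\omega\in Q^u$ and $s_\omega\in Q^s$ by
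\[
\prod_{j\in\omega}A^{-j}\gamma_j=u_\omega s_\omega^{-1},\qquad\text{so that}\qquad xu_\omega=g_\omega\,xs_\omega .
\]
The exponential coordinates of $u_\omega$ and $s_\omega$ are polynomials in the indicator function of $\omega$, of degree bounded in terms of $N$. Splitting the product at $j$ and using induction on $|J|$, we find that
\begin{equation}\label{eq:flip}
\text{adding $j$ to $\omega$ moves $A^au_\omega$ by $O(e^{-\theta(j-a)})$ and $A^bs_\omega$ by $O(e^{-\theta(b-j)})$.}
\end{equation}

For a function $h$ of $\omega$, put $\Delta_Jh=\sum_{\omega\subset J}(-1)^{|J\setminus\omega|}h(\omega)$. The Leibniz rule reads
\begin{equation}\label{eq:leibniz}
\Delta_J(h_1h_2)=\sum_{J_1\cup J_2=J}\Delta_{J_1}h_1\cdot\Delta_{J_2}h_2 .
\end{equation}
Given $C>0$, define a function on $X$ by
\[
\cM_J^I(x)=\sup\bigl|\Delta_J\bigl[\varphi(A^a(x'u_\omega))\,\psi(A^b(x's_\omega))\bigr]\bigr| .
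\]
The supremum is taken over
\begin{itemize}
\item the points $x'$ of the \emph{Bowen ball} $\{x':|A^t(x^{-1}x')|<C\text{ for }t\in I\}$;
\item the jumps at $x'$ with $|\gamma_j|<C$;
\item the holomorphic functions $\varphi,\psi$ bounded by $1$ on the balls of radius $1/C$ about $A^ax'$ and $A^bx'$.
\end{itemize}
The one-sided versions $\cM^{u,I}_J$ and $\cM^{s,I}_J$ are defined by imposing $\psi=1$ and $\varphi=1$, respectively. They are exchanged when $A$ is replaced by $A^{-1}$. For a subinterval $I'$, we write $\cM_J^{I'}$ for $\cM_{J\cap I'}^{I'}$.

\emph{Convention.} In this section and the next, implied constants may depend on $\delta$ and $C$, but not on $n$, $J$ or $x$. The value of $C$ may be larger on the right of an inequality than on the left. We omit additive errors $O(e^{-Kn})$ in which $K$ can be chosen arbitrarily large. Intervals are only cut at times whose distance from $J$ and from the endpoints is at least a fixed multiple of $n$.

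\subsection{Cutting an interval}
We use a Cauchy formula in the style of Rugh \cite{Rug92}. Near $A^tx$, choose holomorphic coordinates $(z,w)\in\CC^k\times\CC^l$ of uniform size such that the two leaves through $A^tx$ are the axes and $\Omega=dz\wedge dw$. To obtain them, straighten the two leaves and replace $z_1$ by a primitive of the density of $\Omega$.

Consider a nearby unstable leaf $w=p(z)$, on which $\Omega^u=\jmath^u(z)\,dz$, and a holomorphic function $\varphi$ on it. Its \emph{moments} are $m^u_\beta=\varphi\,\jmath^up^\beta$, where $\beta$ is a multi-index. A stable leaf $z=q(w)$ with a function $\psi$ has moments $m^s_\alpha=\psi\,\jmath^sq^\alpha$. At the intersection point, $\jmath^u\jmath^s=\det(1-q'p')$, because $\Omega=\Omega^u\wedge\Omega^s$. The value of $\varphi\psi$ at that point is therefore the residue of $\varphi\jmath^u\psi\jmath^s\,dz\,dw$ with respect to $(z-q(w),w-p(z))$. Expanding the Cauchy kernel, and writing $[z^\alpha]$ for a Taylor coefficient, we find that this value is
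\begin{equation}\label{eq:residue}
\sum_{\alpha,\beta}[z^\alpha]m^u_\beta\cdot[w^\beta]m^s_\alpha
=\sum_\beta[w^\beta]\bigl(\psi\,\jmath^s\cdot m_\beta^u\circ q\bigr).
\end{equation}
For $\omega\subset J\cap[a,t]$, let $m^u_\beta(\omega)$ be the moments of the leaf $A^t(xs_\omega)U$ with the function $\varphi\circ A^ag_\omega A^{-t}$. For $\omega\subset J\cap[t,b]$, let $m^s_\alpha(\omega)$ be those of $A^t(xu_\omega)S$ with $\psi\circ A^bg_\omega^{-1}A^{-t}$. We allow $t=b$ in the first case and $t=a$ in the second.

\begin{lemma}\label{lem:cut}
\leavevmode
\begin{enumerate}
\item For each $\beta$, we have $|\Delta_{J\cap[a,t]}m^u_\beta|\lesssim\cM_J^{[a,t]}(x)$ on a polydisc of uniform size. The analogous bound holds for $m^s_\alpha$.
\item We have $\cM_J^{[a,b]}\lesssim\cM_J^{[a,t]}\cM_J^{[t,b]}$ and $\cM_J^{u,[a,b]}\lesssim\cM_J^{[a,t]}\cM_J^{u,[t,b]}$.
\item If $\emptyset\ne J\subset[t,b]$, then $\cM_J^{u,[a,b]}\lesssim e^{-\theta(t-a)}\cM_J^{u,[t,b]}$.
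\item Keep $g_j,\varphi,\psi$ fixed, and move $x'$ by at most $\eta$ at the times $a$ and $b$. Then the difference in the definition of $\cM^I_J$ changes by $O(\eta^\theta\cM_J^I(x))$.
\item For boundedly many intervals $I_i$ with disjoint interiors, $\|\prod_i\cM^{I_i}_{J_i}\|_2\lesssim\prod_i\|\cM^{I_i}_{J_i}\|_2$. Some of the factors may be one-sided.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:flip}, the graphs $p$ are exponentially small in $n$. So the terms of \eqref{eq:residue} with $|\beta|$ above a large constant contribute $O(e^{-Kn})$. Apply the second sum in \eqref{eq:residue} to any nearby stable leaf, with $\psi=w^\beta/\jmath^s$. Writing $\Delta=\Delta_{J\cap[a,t]}$, we obtain
\[
\Bigl|(\Delta m^u_\beta)(q(0))+\sum_{\beta'>\beta}[w^{\beta'-\beta}]\bigl((\Delta m^u_{\beta'})\circ q\bigr)\Bigr|\lesssim\cM_J^{[a,t]}(x).
\]
The points $q(0)$ fill a polydisc. The claim follows by descending induction on $|\beta|$, using Cauchy estimates on slightly shrinking polydiscs.

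(2) Split $\omega$ at $t$ into $\omega^-$ and $\omega^+$. The leaves $xs_{\omega^-}U$ and $xu_{\omega^+}S$ meet at $g_{\omega^-}^{-1}xu_\omega$. Apply $\Delta_J$ to the first sum in \eqref{eq:residue}, and use (1) and its proof. If $\psi=1$, the stable moments are bounded by the one-sided function.

(3) The operator $\Delta_J$ kills constants. On the local unstable leaf of $A^tx'$, the function $\varphi\circ A^{a-t}$ is constant up to $O(e^{-\theta(t-a)})$. Extend it to a ball, independently of $w$.

(4) Move the stable leaf of $x'$, and use (1) in the second sum of \eqref{eq:residue}. Then move the unstable leaf in the same way.

(5) A Bowen ball over $I$ has measure comparable to $D^{-|I|}$. Up to changing $C$, the number $\|\cM^I_J\|_2^2$ is thus comparable to $D^{-|I|}\sum\cM^I_J(x)^2$, summed over a maximal separated set of orbit segments. A separated set for a union of consecutive intervals injects into the product of finer such sets for the pieces. On the unused pieces, take the constant function $1$.
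\end{proof}

\subsection{Nonlinear expressions}
Let $\lambda\in[0,\infty]$ be the supremum of the numbers $\lambda'$ with the following property. There is $\eps>0$ such that, for all $\delta$ and $C$,
\[
\|\cM_J^I\|_2\lesssim e^{-\lambda'n}\qquad\text{whenever $J$ is $\eps$-dense and $\delta$-separated in $I$.}
\]
Fix $x$ and the $g_j$. An \emph{observable} is a Banach-valued function $h(\omega)$ with finitely many components of the following kinds, taken at arbitrary times $a'\le a$ and $b'\ge b$.
\begin{enumerate}
\item[(i)] The value $\varphi(A^{a'}(x'u_\omega))\psi(A^{b'}(x's_\omega))$, as a bounded function of $x'$ in a Bowen ball. Here $u_\omega$ and $s_\omega$ are computed at $x'$.
\item[(ii)] A moment $m^u_\beta$ at time $b'$, or $m^s_\alpha$ at time $a'$, as a bounded holomorphic function.
\item[(iii)] The exponential coordinates of $A^{a'}u_\omega$ or of $A^{b'}s_\omega$.
\end{enumerate}

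\begin{lemma}\label{lem:nonlinear}
For each $\lambda'<\lambda$ there is $\eps>0$ with the following property. If $J$ is $\eps$-dense and $\delta$-separated, there is a function $\cE$ on $X$ such that
\[
\|\cE\|_2\lesssim e^{-\lambda'n}\qquad\text{and}\qquad|\Delta_J\Phi(h(\omega))|\lesssim\cE(x).
\]
Here $h$ is any observable, and $\Phi$ is any smooth function with bounded derivatives near $h(\emptyset)$. The estimate is uniform in $a'$ and $b'$.
\end{lemma}

\begin{proof}
We may assume $\lambda'>0$. Choose $\lambda''<\lambda$ and $\eta>0$ with $(1-3\eta)\lambda''>\lambda'$. Choose a small $\eps'$ that works for $\lambda''$ in the definition of $\lambda$. Let $I'$ be $I$ with a piece of length $\eta n$ removed at each end.

By \eqref{eq:flip}, we have $|\Delta_{J'}h|\lesssim e^{-\theta\dist(j,\partial I)}$ whenever $j\in J'\subset J$. So we may replace $\Phi$ by a Taylor polynomial at $h(\emptyset)$. By \eqref{eq:leibniz}, it remains to bound boundedly many products $\prod_i|\Delta_{J_i}h|$ with $\bigcup_i J_i=J$.

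If more than $p=\lceil\lambda'/(\theta\eta)\rceil$ of the sets $J_i$ meet $I'$, the product is $O(e^{-\lambda'n})$. Otherwise Lemma~\ref{lem:cover} gives disjoint intervals $L$ of total length at least $(1-3\eta)n$, and a set $J_{i(L)}$ that is $\eps'$-dense in each. Since $\eps'$ is small, $\Delta_{J_{i(L)}}$ kills the components of kind (iii). By Lemma~\ref{lem:cut}(1) and (2), the product is $O(\prod_L\cM^L_{J_{i(L)}}(x))$. Let $\cE$ be $e^{-\lambda'n}$ plus the sum of these products, and apply Lemma~\ref{lem:cut}(5).
\end{proof}

\section{Super-exponential decay}\label{sec:decay}

The purpose of this section is to prove that $\lambda=\infty$. The main point is that the one-sided differences decay strictly faster than the two-sided ones.

\begin{proposition}\label{prop:gain}
Suppose that $\lambda<\infty$. There are $c,\eps_1>0$ such that $\|\cM_J^{u,I}\|_2\lesssim e^{-(\lambda+c)n}$ whenever $J$ is $\eps_1$-dense and $\delta$-separated. The same holds for $\cM_J^{s,I}$.
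\end{proposition}

\begin{proof}
Take $I=[0,n]$, and put $j_0=\max J$ and $J'=J\setminus\{j_0\}$. Then $n-j_0\le\eps_1n$. Let $\cE$ be given by Lemma~\ref{lem:nonlinear} for $J'\subset[0,j_0]$. For any prescribed $\lambda'<\lambda$, we have $\|\cE\|_2\lesssim e^{-\lambda'n}$ once $\eps_1$ is small.

Fix the jumps $\gamma_j$, so that the $u_\omega$ do not depend on $x$. Fix a holomorphic function $\varphi$ bounded by $1$ on a ball in $N$, and a Lie-smooth cut-off $\chi\ge0$ supported in that ball. For $t\ge n$, put
\[
F(x)=\Delta_{J'}\varphi(xu_\omega),\qquad
T_t(x)=\Delta_{J'}\tau_t^\varphi(xu_\omega),\qquad
\widetilde H_t(x)=\Delta_{J'}H_t^\varphi(xu_\omega).
\]

\emph{Step 1: $|T_t|_t+|\widetilde H_t|_t\lesssim\cE$.}
Apply $A^tg_\omega^{-1}$, and use the equivariance of the smoothing and of $\Omega^u$. By the implicit function theorem, the normalised coefficients of $\tau_t^\varphi(xu_\omega)$ and $H_t^\varphi(xu_\omega)$ are smooth functions of three objects in the chart at $A^tx$:
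\begin{itemize}
\item the graph of the leaf $A^t(xs_\omega)U$, which is a quotient of moments;
\item the density $m_0^u$ of the transported form;
\item the parametrisation $v\mapsto A^t(xs_\omega)v$ for small $v$, in the supremum norm.
\end{itemize}
Put $x'=xA^{-t}v$. The point $A^t(xs_\omega U\cap x'S)$ is an observable of kind (i). Since $s_\omega$ is central modulo $P$, the point $A^t(xs_\omega)v$ is its translate by an element of $P$ that depends polynomially on $A^ts_\omega$ and $v$. As $P$ acts smoothly, all three objects are smooth functions of observables. So Lemma~\ref{lem:nonlinear} gives the bound.

The bound persists if the summands are multiplied by a smooth function of $u_\omega$. It also persists under two kinds of derivatives. A derivative along $Y\in\fu$ with $|A^tY|\le1$ falls on $\rho$. A derivative along a bounded $Z\in\fp^u$ at the point $y$ replaces $\varphi$ by its derivative along $\Ad(y)Z$ for the left action of $P$. That derivative is again holomorphic.

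\emph{Step 2: the forms are almost closed.}
Let $Y_i$ be a basis of $\fu$, with dual basis $\vartheta^i$. For $y\in Q^u$ and any form $\alpha$,
\[
d(\alpha(\cdot\,y))-(d\alpha)(\cdot\,y)=\sum_i\vartheta^i\wedge\bigl((\Ad(y^{-1})Y_i-Y_i)\alpha\bigr)(\cdot\,y),
\]
and $\Ad(y^{-1})Y_i-Y_i\in\fp^u$. Step 1, \eqref{eq:wedge} and \eqref{eq:tau} therefore give
\begin{equation}\label{eq:almost}
|dT_t|_t+|T_{t+1}-T_t-d\widetilde H_t|_t\lesssim e^{-\theta t}\cE .
\end{equation}
The same holds for the right translates of $T_t$, $\widetilde H_t$ and $\cE$ by a small $y\in Q^u$. Put
\[
I_t(y)=\int_N\chi(x)\,T_t(xy)\wedge\overline{T_t(x)}\,dx .
\]
By \eqref{eq:almost} and Stokes' formula on the leaves, $|I_{t+1}-I_t|\lesssim e^{-\theta t}\|\cE\|_2^2$. Also $|\tau_t^\varphi-\varphi\tau^1_t|_t\to0$ uniformly as $t\to\infty$. Lemma~\ref{lem:divcurl} identifies the limit of $I_t$, and we obtain
\begin{equation}\label{eq:autocorr}
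\kappa_0\int\chi(x)F(xy)\overline{F(x)}\,dx=I_n(y)+O(e^{-\theta n}\|\cE\|_2^2).
\end{equation}

\emph{Step 3: $I_n$ varies slowly.}
Let $Y\in\operatorname{Lie}Q^u$ satisfy $|A^nY|=1$. For $|r|\le e^{\theta n/2}$, put $\beta(r)=I_n(e^{rY})$ and $T'=T_n(\cdot\,e^{rY})$. The derivative $\beta^{(M)}(r)$ is obtained by replacing $T'$ by $Y^MT'$ in the integral. By \eqref{eq:cartan},
\[
Y^MT'=d(i_YR_YT')+i_Yd(R_YT').
\]
The operators $i_Y$ and $\nu_Y$ are bounded for $|\cdot|_n$, so $|i_YR_YT'|_n\lesssim\cE(\cdot\,e^{rY})$. The operator $d$ commutes with $Y+\nu_Y$, and $[d,Y]=\sum_i\vartheta^i\wedge[Y_i,Y]$ with $[Y_i,Y]\in\fp^u$. As in Step 2, it follows that $|d(R_YT')|_n\lesssim e^{-\theta n}\cE(\cdot\,e^{rY})$. Stokes' formula now gives
\[
|\beta^{(M)}|\lesssim e^{-\theta n}\|\cE\|_2^2,\qquad|\beta|\lesssim\|\cE\|_2^2 .
\]
By interpolation, $|\beta'|\lesssim e^{-\theta n/M}\|\cE\|_2^2$.

Take $y=u_{\{j_0\}}$. Then $y=e^{rY}$ with $|r|\lesssim e^{O(\eps_1n)}$, and $|y|\lesssim e^{-\theta j_0}$. For small $\eps_1$, we deduce from \eqref{eq:autocorr} that
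\[
\int\chi(x)|F(xy)-F(x)|^2dx\lesssim e^{-\theta n/(2M)}\|\cE\|_2^2 .
\]
The elements $u_{\omega\cup\{j_0\}}$ and $yu_\omega$ differ by an element of $P^u$. This element is a polynomial in $u_\omega$ and $A^{j_0}s_\omega$, with coefficients $O(e^{-\theta j_0})$. Lemma~\ref{lem:nonlinear} thus gives
\[
\Delta_J\varphi(xu_\omega)=F(xy)-F(x)+O(e^{-\theta j_0}\cE(xy)).
\]
Put $c_1=\theta/(8M)$ and take $\lambda'>\lambda-c_1$. Then
\begin{equation}\label{eq:fixed}
\int\chi(x)|\Delta_J\varphi(xu_\omega)|^2dx\lesssim e^{-2(\lambda+c_1)n}.
\end{equation}

\emph{Step 4: the supremum.}
Let $F^\sharp(x)$ be the supremum of $|\Delta_J\varphi(xu_\omega)|$ over $\varphi$ and the jumps. To handle $\varphi$, expand it in power series in finitely many small charts and sum \eqref{eq:fixed} over the monomials. The jumps lie in finitely many cosets of $P$. In each coset, the difference is a smooth function of the $P$-parameters with bounded derivatives. By Sobolev interpolation, its supremum is bounded by its $L^2$-norm in these parameters, raised to any prescribed power less than $1$. Hence $\|F^\sharp\|_2\lesssim e^{-(\lambda+c_1/2)n}$.

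Now average Lemma~\ref{lem:cut}(4) over a Bowen ball of radius $\eta$, whose relative measure is $\eta^{O(1)}$. We obtain
\[
\|\cM^{u,I}_J\|_2\lesssim\eta^{-O(1)}\|F^\sharp\|_2+\eta^\theta\|\cM^I_J\|_2 .
\]
Take $\eta=e^{-c_2n}$, where $c_2$ is a small multiple of $c_1$. Finally, choose $\lambda'$ also greater than $\lambda-\theta c_2/2$, and choose $\eps_1$ accordingly.
\end{proof}

\begin{theorem}\label{thm:decay}
We have $\lambda=\infty$. Consequently, for each $K$ there is $\eps>0$ such that $|\Delta_J\Phi(h(\omega))|\lesssim e^{-Kn}$ in Lemma~\ref{lem:nonlinear}, uniformly in $x$.
\end{theorem}

\begin{proof}
Suppose that $\lambda<\infty$, and take $c$ and $\eps_1$ from Proposition~\ref{prop:gain}. Choose $\lambda'<\lambda$ very close to $\lambda$, then $\eta$ very small, and then $\eps$ much smaller. Let $J$ be $\eps$-dense and $\delta$-separated in $I=[0,n]$. By \eqref{eq:leibniz},
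\[
\cM^I_J\le\sum_{J_1\cup J_2=J}\cM^{u,I}_{J_1}\cM^{s,I}_{J_2}.
\]
Consider one term. By symmetry, we may assume that $J_1$ meets the middle third of $I$. Put $t=\max J_1+\lfloor\delta n/2\rfloor$, so that $t\ge n/3$.

Suppose first that $J_1$ is $\eps_1$-dense in $[0,t]$. Proposition~\ref{prop:gain} applies to $\cM^{u,[0,t]}_{J_1}$. If $n-t<\eta n$, bound the second factor by a constant. Otherwise, note that $J_2$ agrees with $J$ on $[t,n]$, so the second factor is $O(\cM_J^{[t,n]})$. By Lemma~\ref{lem:cut}(5), the term has $L^2$-norm $O(e^{-(\lambda+c/4)n})$.

Suppose next that $J_1$ is not $\eps_1$-dense in $[0,t]$. Then $J_1$ misses an interval $I_0$ of length $\eps_1n/3$ that lies before $\max J_1$. Apply Lemma~\ref{lem:cover} to $J_1$ and $J_2$, with $I'=[\eta n,n-\eta n]$ and with $\eps'\ll\eps_1$ small enough for $\lambda'$. The resulting intervals $L$ in which $J_1$ is dense stay away from the middle half of $I_0$. Use Lemma~\ref{lem:cut}(3) across that middle half, and Lemma~\ref{lem:cut}(2) elsewhere. The term is then
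\[
O\Bigl(e^{-\theta\eps_1n/6}\prod_L\cM^L_{J_{i(L)}}\Bigr).
\]
By Lemma~\ref{lem:cut}(5), its $L^2$-norm is $O(e^{-(\lambda+\theta\eps_1/7)n})$.

Together, the two bounds contradict the definition of $\lambda$. The last assertion follows from the form of $\cE$, since $\sup\cM^L_J\lesssim D^{|L|/2}\|\cM_J^L\|_2$.
\end{proof}

\section{Spectra of holomorphic functions on an unstable leaf}\label{sec:spec}

Let $\cP$ be the algebra of holomorphic functions on the leaf $U$ that grow polynomially in $|u|$. Let $\cP_d$ consist of those that are $O(e^{dn})$ on $A^nB$ for $n\ge0$. By the Poincar\'e--Dulac theorem \cite[Appendix]{RR88}, a biholomorphism $U\cong\CC^k$ conjugates $A$ to a triangular polynomial automorphism. Its iterates have bounded degree. Hence the coordinates belong to $\cP=\bigcup_d\cP_d$, and each $\cP_d$ is finite-dimensional. The group $P^u$ acts on $\cP_d$. It acts unipotently, because $A^{-1}$ preserves $\cP_d$ and contracts $P^u$.

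We identify $U$ with $N/S$, so that $N$ acts on functions on $U$. Since $P$ is normal, $PuS=P^uuS$. It follows that all translates of a given $F\in\cP$ are polynomial along the $P$-orbits, with a common bound on the degree.

Let $V=Q^u/P^u$, and let $g\mapsto\bar g$ be the projection $Q\to V$ with kernel $PQ^s$. Let $\TT$ be the character group of the lattice $(\Gamma\cap Q)/(\Gamma\cap P)$. It is a torus on which $A$ acts hyperbolically. The homomorphism $\iota\colon V^*\to\TT$ given by $\iota(\xi)(\gamma)=e^{i\xi(\bar\gamma)}$ is equivariant and locally injective.

\begin{proposition}\label{prop:spec}
There is a closed, symmetric, $A$-invariant set $\mathcal K\subset\TT$ of upper box dimension zero with the following property. For each $F\in\cP$, each $v\in U$ and each polynomial section $\sigma\colon V\to Q^u$, the spectrum of $y\mapsto F(\sigma(y)v)$ lies in $\iota^{-1}(\mathcal K)$.
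\end{proposition}

Fix a finite generating set of $\Gamma\cap Q$. Let $J\subset[0,n]$ be $\eps$-dense and $\eps/10$-separated. For $j\in J$, choose a generator $\gamma_j$, and put
\[
g_j=A^{-j}\gamma_j,\qquad \ba=\prod_{j\in J}(g_j-1)=\Delta_Jg_\omega\in\CC[\Lambda].
\]
Group elements act on functions and forms by push-forward.

\begin{lemma}\label{lem:power}
There are $\eps$ and $n_0$, independent of $F\in\cP$, such that for $n\ge n_0$ and all $t\ge0$,
\[
|\ba^tF(v)|\le C e^{-nt}(1+t+|v|)^C .
\]
Here $C$ depends on $F$ and $\ba$. A bound of the same form holds if boundedly many factors from a fixed finite subset of $\CC[\Lambda]$ are inserted in $\ba^t$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Dolbeault class representing $F$.}
Let $\Box$ be the Dolbeault Laplacian of $N$. Put $\Theta=\phi(\sqrt\Box)$, where $\phi$ is even, $\phi(0)=1$ and $\hat\phi\in C_c^\infty$. Then $\Theta$ is smoothing, and $1-\Theta=\bar\partial\mathsf h+\mathsf h\bar\partial$ for a pseudodifferential operator $\mathsf h$. Both operators commute with $G$ and have finite propagation \cite{CGT82}. Put $\Pi=\Theta A^{n*}\Theta A^{-n*}$. This operator also commutes with $G$.

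Let $\alpha$ be a smooth $\bar\partial$-closed $(0,l)$-form whose support is proper over $N/S$. Put
\[
\cR\alpha(v)=\int_{vS}\Omega^s\wedge\alpha .
\]
The transform $\cR$ commutes with $G$, and $\cR\Pi=\cR$ by Stokes' formula.

Now let $\alpha$ be the image under $\Theta$ of the closed $(0,l)$-current $\eta\mapsto\int_UF\,\Omega^u\wedge(\eta/\Omega)$. The wave front sets of this current and of its image under $\mathsf h$ are conormal to $U$. So both currents restrict to each $vS$, which meets $U$ transversally at the single point $v$. Since $\Omega=\Omega^u\wedge\Omega^s$, Stokes' formula gives $\cR\alpha=\pm F$. The form $\alpha$ grows polynomially and is supported within bounded distance of $U$.

\emph{Step 2: averaging over $P$.}
Use exponential coordinates adapted to the upper central series and to the splitting into $U$ and $S$. Recall that $P=Z_i$. Choose exponents $e_1\gg\dots\gg e_i=1$, and put $e_j=0$ for $j>i$. Given $T>1$, let $\mathcal B(r)$ be the box in which the coordinates of the layer $Z_j/Z_{j-1}$ are at most $rT^{e_j}$.

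Choose a compactly supported smooth density on $P$, of mass one and $L^1$-norm at most $2$, whose moments of positive order vanish up to the degree of $F$ along $P$. Such a density is obtained by Lagrange extrapolation from dilates of a bump function at widely separated scales. Dilate it by $T^{e_j}$ in the $j$-th layer, and let $\kappa$ be the resulting averaging operator. If $P=1$, take $\kappa=1$. Then $\kappa$ fixes all translates of $F$, so
\begin{equation}\label{eq:iterate}
\ba^tF=\pm\cR\bigl((\ba\kappa\Pi)^t\alpha\bigr).
\end{equation}

In each layer, the group law is the sum of the coordinates plus a polynomial in the coordinates of the higher layers. Solving layer by layer, we find $r=O((1+t+|v|)^{O(1)})$ such that the right side of \eqref{eq:iterate} at $v$ involves only points of $\mathcal B(r)$, at every stage of the iteration. Take $T$ to be a large constant times a large power of $r$. For $x\in\mathcal B(r)$, the commutator $z=g_\omega^{-1}xg_\omega x^{-1}$ then lies in $P\cap\mathcal B(T^{-1/2})$. Hence $\|z_*\kappa-\kappa\|_{L^1}$ is as small as we wish.

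\emph{Step 3: one iteration.}
We claim that on this region
\begin{equation}\label{eq:contract}
|\ba\kappa\Pi\beta|\le e^{-n}\sup|\beta|,
\end{equation}
where the supremum is over the points on which the left side depends, slightly enlarged. Normalise this supremum to be $1$, and put $\beta'=\Theta A^{-n*}\kappa\beta$. Each derivative of $\beta'$ is $O(e^{C_0n})$, where $C_0$ and the implied constants do not depend on $F$. Let $\Theta_{x_0}$ be the kernel of $\Theta$ at $x_0$. Then
\[
\ba\kappa\Pi\beta(x_0)=\Delta_J\int\Theta_{x_0}\wedge g_{\omega*}A^{n*}\beta'.
\]
The smooth volume $|\Omega\wedge\bar\Omega|$ is Haar measure. In the term indexed by $\omega$, we may therefore take the point of integration to be $xu_\omega$, where $g_\omega=u_\omega s_\omega^{-1}$. The form $A^{n*}\beta'$ is a $\kappa$-average. By Step 2, replacing $g_\omega$ by $xg_\omega x^{-1}$ causes an arbitrarily small error.

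The integrand is now built from the pull-back of $\beta'$ by $\Psi_\omega=A^n\circ(xg_\omega^{-1}x^{-1})$. This map sends $xu_\omega$ to $A^n(xs_\omega)$, and both points are observables for the jumps $\gamma_j$ at $x$. We check that $c_u^{-n}d\Psi_\omega$ is a smooth function of observables. The spaces $E^u$ and $E^s$ at the two points are given by derivatives of quotients of moments. So are the matrices of $d\Psi_\omega|_{E^s}$ and $(d\Psi_\omega|_{E^u})^{-1}$: take $\psi$ and $\varphi$ to be coordinate functions. The determinant of the latter matrix is $c_u^{-n}$ times a quotient of densities $\jmath^u$. Cramer's rule then gives $d\Psi_\omega|_{E^u}$.

Thus the integrand is $e^{C_1n}$ times a smooth function of observables with bounded derivatives, where $C_1$ depends only on the setting. Apply Theorem~\ref{thm:decay} with $K=C_1+2$. This proves \eqref{eq:contract} for $n\ge n_0$, with $\eps$ and $n_0$ independent of $F$.

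The supremum of $|\alpha|$ on $\mathcal B(r)$ and the volume of $vS\cap\mathcal B(r)$ are polynomial in $1+t+|v|$. The estimate now follows from \eqref{eq:iterate} and \eqref{eq:contract}. Each inserted factor costs only a constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
Let $F\in\cP_d$, let $F_m$ be a basis of $\cP_d$, and put $\widetilde F(y)=F(\sigma(y)v)$. For $g\in Q$, the points $\sigma(y-\bar g)v$ and $g^{-1}\sigma(y)v$ of $N/S$ differ by an element of $P^u$ that is polynomial in $(y,g)$. Hence
\[
\widetilde F(y-\bar g)=\sum_mp_m(y,g)\,(gF_m)(\sigma(y)v)
\]
for some polynomials $p_m$.

A polynomial on $Q$ is a matrix coefficient of a unipotent representation $\varpi$. Write $\ba=\sum\ba(g)g$. The matrix $\sum\ba(g)\,g\otimes\varpi(g)$ is triangular with diagonal entries $\ba$. The entries of its $t$-th power are sums of polynomially many words, in each of which all but boundedly many factors equal $\ba$.

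Let $\bar\ba$ be the image of $\ba$ in $\CC[V]$. Lemma~\ref{lem:power} now gives $|\bar\ba^t\widetilde F(y)|\le Ce^{-nt}(1+t+|y|)^C$. Let $\hat\ba$ be the Fourier multiplier of $\bar\ba$, and let $\chi$ be a test function supported where $|\hat\ba|>e^{-n}$. Pair the Fourier transform of $\bar\ba^t\widetilde F$ with $\chi/\hat\ba^t$, and let $t\to\infty$. We conclude that $|\hat\ba|\le e^{-n}$ on the spectrum of $\widetilde F$. The family of all $(F,v,\sigma)$ is preserved by $A$, so $[0,n]$ may be replaced by any interval of length $n$.

Let $\mathcal K$ be the set of $\zeta\in\TT$ such that
\[
\prod_{j\in J}|\zeta(A^{-j}\gamma_j)-1|\le e^{-|I|}
\]
for all intervals $I$ of length at least $n_0$, all $\eps$-dense and $\eps/10$-separated $J\subset I$, and all generators $\gamma_j$. This set is closed, symmetric and invariant, and $\iota^{-1}(\mathcal K)$ contains all the spectra.

Suppose that $\mathcal K$ carries an ergodic measure other than the Dirac mass at the trivial character. For a generic $\zeta$, there are a generator $\gamma$ and $\eta\in(0,1)$ such that the times $j$ with $|\zeta(A^{-j}\gamma)-1|>\eta$ have a positive density. For large $n$, these times contain an admissible $J\subset[0,n]$. Then $\eta^{10/\eps}\le e^{-n}$, which is absurd. By the variational principle, $\mathcal K$ has zero entropy. It is therefore covered by $e^{o(n)}$ Bowen balls over $[-n,n]$, each of diameter $O(e^{-\theta n})$. So its upper box dimension is zero.
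\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{lemma}\label{lem:poly}
The left translates of $\cP_d$ by $Q^u$ span a finite-dimensional space $\mathcal V$, on which $Q^u$ acts algebraically.
\end{lemma}

\begin{proof}
The sum $\mathcal K_p$ of $p$ copies of $\mathcal K$ is closed and invariant, and has upper box dimension zero. We claim that $\iota^{-1}(\mathcal K_p)$ is thin. Indeed, $O(\log r)$ steps of the contraction of $V^*$ map the ball of radius $r$ into a ball on which $\iota$ is bi-Lipschitz. Points at distance at least $1$ remain at distance at least $r^{-O(1)}$. So a unit-separated subset of $\iota^{-1}(\mathcal K_p)$ has $r^{o(1)}$ points in the ball of radius $r$.

Let $F\in\cP_d$ and $\widetilde F(y)=F(\sigma(y)v)$. By Cauchy estimates, $\widetilde F$ is locally H\"older, with polynomially growing norms. Consider a monomial in $p$ translates of $\widetilde F$ and their conjugates. It is a product of $2p$ functions, each a translate of some $\widetilde{F^m}$ or of its conjugate. Since $F^m\in\cP$, Proposition~\ref{prop:spec} shows that its spectrum lies in $\iota^{-1}(\mathcal K_{2p})$. Lemma~\ref{lem:thin}, applied to the real and imaginary parts, shows that $\widetilde F$ is a polynomial.

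As $P^u$ acts unipotently on $\cP_d$, the function $q\mapsto F(qv)$ is a polynomial on $Q^u$. The growth of $F$ bounds its degree independently of $v$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:step}
The group $Q$ acts holomorphically on $N$ by left translations.
\end{proposition}

\begin{proof}
Let $L\subset Q^u$ be the stabiliser of $\cP_d$ in the Grassmannian of $\mathcal V$. It is an $A$-invariant algebraic subgroup that contains $P^u$. So $Q^u/L$ is a vector space on which $A$ is expanding. Algebraic orbits are locally closed, so $Q^u/L$ is homeomorphic to the orbit of $\cP_d$.

Let $\gamma\in\Gamma\cap Q$, and write $\gamma=us^{-1}$ with $u\in Q^u$ and $s\in Q^s$. For $F\in\cP_d$,
\[
F(A^n(u)v)=(F\circ A^n(\gamma))(A^n(s)v).
\]
The right side comes from a holomorphic function on the leaf $A^n(s)U$, and these leaves converge to $U$. Hence every limit of the translates of $\cP_d$ by $A^nu$ consists of holomorphic elements of $\mathcal V$. Such elements satisfy the growth condition of $\cP_d$, so the limit is $\cP_d$ itself. Thus $A^nu\to0$ in $Q^u/L$, which forces $u\in L$. These elements $u$ span $V$, so $L=Q^u$.

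For large $d$, the space $\cP_d$ contains global coordinates. So $Q^u$ acts holomorphically on $U$. We finish by a closure argument, as in \cite[Section~3]{Zha26b}. Left translation by $q$ is holomorphic on $U$ for every $q\in\Lambda Q^u$. This set is dense in $Q$, because $A$ is hyperbolic on the torus $Q/\Lambda$. So the same holds for all $q\in Q$. Since $Q$ is normal, each $q\in Q$ is holomorphic on every leaf $\gamma U$ with $\gamma\in\Gamma$. By density, it is holomorphic on every unstable leaf. Replacing $A$ by $A^{-1}$ gives the stable leaves, and Journ\'e's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $P=1$ and apply Proposition~\ref{prop:step} along the upper central series. All left translations of $N$ are then holomorphic. This action is continuous, hence smooth by \cite{BM46}, and it is simply transitive. Its orbit map through $e$ is the identity of $N$. So the identity is a diffeomorphism from the Lie group to the complex manifold, and the complex structure is left-invariant. The deck transformations of $N\to X_0$ are affine, and they are holomorphic by construction. Therefore $X_0$ is a complex infra-nilmanifold and $h$ is biholomorphic.
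\end{proof}

\end{document}
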